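\documentclass[10pt,journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{An Exponential Separation between Scalar and Vector Linear Index Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \emph{index coding} problem, a sender broadcasts a function of $k$ messages to clients, each of which wants one message and already knows some of the others. A \emph{scalar linear} code treats each message as one field element, whereas a \emph{vector linear} code first cuts it into packets. El Rouayheb, Sprintson and Georghiades showed that vector linear codes can be strictly better. To our knowledge, the largest advantage established so far is a factor of order $\log k$.

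In this paper, we show that the scalar rate can be exponential in a power of the vector rate. For every $\varepsilon>0$, we give instances with $k$ messages, $k$ clients and symmetric side information that have vector linear codes of rate $(\log k)^{O(1)}$ over every finite field, while every scalar linear code, over any field, needs $k^{1/2-\varepsilon}$ transmissions. Polynomial lower bounds persist for linear codes of moderate block length, for codes that mix fields, and for non-linear binary codes with additive encoders. The vector codes rely on coding coefficients that do not commute.
\end{abstract}

\section{Introduction}

A sender that serves several clients over one broadcast channel can save transmissions when the clients have stored or overheard some of the messages. The \emph{Index Coding} problem \cite{BK06,BBJK11} asks how large the saving can be. It is also a test case for network communication in general. El Rouayheb, Sprintson and Georghiades \cite{ESG10} reduced linear network coding and matroid representation to it, and the first reduction was later extended to non-linear codes \cite{EEL15}.

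The best understood index codes are the \emph{scalar linear} ones, whose optimal length is the minrank of the side information graph \cite{BBJK11}. A \emph{vector linear} code divides each message into $n$ packets and uses matrices as coding coefficients. For example, place five clients on a cycle, and let each know the messages wanted by its two neighbors. A scalar linear code needs three transmissions. If the messages are cut in two, the sender can transmit one sum of two packets for each edge of the cycle, and the rate drops to $5/2$.

The gain in this example comes from time sharing among scalar codes. The examples of \cite{ESG10}, obtained from the M-network \cite{MEHK03} and the non-Pappus matroid, show that the phenomenon is more general, but their gains are also small. This leaves a basic question. Does the minrank determine the best linear rate up to a small factor, or can vector codes solve instances that are far beyond the reach of scalar codes? We show that the second alternative holds.

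\subsection*{Related Work}

Alon et al.\ \cite{AHLSW08} found instances whose rate is bounded for long messages and unbounded, of order at least $\log\log k$, for one-bit messages. Haviv \cite{H19} proved topological lower bounds on the real minrank, which Alishahi and Meunier \cite{AM21} strengthened and extended to every field. Applied to complements of Kneser graphs, these give a ratio of order $\log k$ between the scalar and vector linear rates. We know of no larger ratio. In graph theory, the two rates appear as the Haemers bound \cite{H78} and its fractional version \cite{B13,BC19}.

Polynomial gaps are known between other classes of codes. Lubetzky and Stav \cite{LS09} separated non-linear codes from scalar linear ones by exploiting the characteristic of the field. Their lower bound rests on a product inequality that vector linear codes also satisfy, so it does not distinguish the two kinds of linear codes. Blasiak, Kleinberg and Lubetzky \cite{BKL11} gave a polynomial separation between non-linear and vector linear codes.

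Our construction borrows an idea from complexity theory. Potechin \cite{P17} showed that every Boolean function has branching programs of linear amortized size, by working with all functions at once. A related symmetrization was used by Razborov \cite{R92}. Applebaum et al.\ \cite{AARV17} and Applebaum and Arkis \cite{AA18} used the same principle to show that long secrets are much cheaper than short ones in linear schemes for conditional disclosure and secret sharing. Lemma~\ref{lem:split} below is a matrix form of this idea, phrased in the manner of the game of Karchmer and Wigderson \cite{KW90}.

Our lower bound uses the counting of zero patterns of polynomials, which has been applied to subspace representations of graphs \cite{PR92}. Lemma~\ref{lem:patterns} adapts the argument of R\'onyai, Babai and Ganapathy \cite{RBG01} and its extension to all fields at once by Nelson \cite{N18}.

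\subsection*{Contributions}

We construct instances with $k$ messages whose vector linear rate is polylogarithmic in $k$ over every finite field, and whose scalar linear rate is at least $k^{1/2-\varepsilon}$ over every field. The ratio of the two rates can be made $k^{1/2-o(1)}$. No ratio can exceed $k$.

Each instance is a superposition of about $\log k$ instances of rate at most two. The obvious way to combine codes for them multiplies their rates. We show that vector codes can combine them at a cost polynomial in their number, and that scalar codes cannot. The new ingredients are the instances, an inclusion--exclusion formula that turns Lemma~\ref{lem:split} into an index code, and the observation that a short code nearly determines the instance it serves.

Section~\ref{sec:model} defines the instances and states the main theorem. Section~\ref{sec:code} constructs the vector codes, and Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:consequences} treats block lengths, mixed and additive codes, and networks. Section~\ref{sec:discussion} discusses the Haemers bound and the limits of our results, and Section~\ref{sec:conclusion} concludes.

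\section{Model}\label{sec:model}

Logarithms are to base two unless a base is shown, and $[b]=\{1,\dots,b\}$.

\subsection{Index Coding}

We only need instances of the following kind. Let $H$ be an undirected graph, called the \emph{conflict graph}, on a set $X$ of $k$ vertices, and let $N(x)$ be the set of neighbors of $x$. Each $x\in X$ has a message $\xi_x$ and a client. Client $x$ wants $\xi_x$, and knows $\xi_y$ for all $y\notin N(x)\cup\{x\}$. The side information graph is thus the complement of $H$. For $Y\subseteq X$, the \emph{restriction} of the instance to $Y$ is the instance given by the subgraph induced on $Y$.

\begin{definition}[Linear Index Code]
A linear index code over a field $\F$, of \emph{block length} $n\ge1$ and \emph{length} $\ell$, is a linear map $f:(\F^n)^X\to\F^\ell$ such that every client $x$ can recover $\xi_x$ from $f(\xi)$ and its side information, for all $\xi\in(\F^n)^X$. Its \emph{rate} is $\ell/n$. The code is \emph{scalar} if $n=1$.
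\end{definition}

As in \cite{ESG10}, $\lambda^*(n,q)$ denotes the least rate of a linear code of block length $n$ over $\F_q$.

\subsection{The Instances}

Let $k$ be large and let $d\ge2$ be an integer. Choose a prime $w$ with $3\log k\le w\le6\log k$, and put
\[
b=\left\lceil\frac{\log_w k}{d}\right\rceil,\qquad P=w^b .
\]
Then
\begin{equation}\label{eq:par}
b\le w,\qquad k^3\le2^w\le k^6,\qquad P\le w\,k^{1/d}.
\end{equation}

Let $\Omega$ be the additive group of polynomials over $\F_w$ of degree less than $d$. Since $|\Omega^b|=w^{db}\ge k$, we can fix a set $X\subseteq\Omega^b$ of size $k$. A vertex is thus a tuple $x=(x_1,\dots,x_b)$ of polynomials. For $j\in\F_w$ we write
\[
x(j)=(x_1(j),\dots,x_b(j))\in\F_w^b .
\]

A \emph{labeling} $z$ assigns to each $x\in X$ a \emph{label} $z(x)=(z_j(x))_{j\in\F_w}\in\{0,1\}^w$. In a \emph{random labeling}, all these bits are uniform and independent.

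\begin{definition}\label{def:instance}
The instance $\I_z$ has the conflict graph on $X$ in which $x$ and $y$ are adjacent if and only if, for some $j\in\F_w$,
\[
x(j)=y(j)\quad\text{and}\quad z_j(x)\ne z_j(y).
\]
\end{definition}

For $j\in\F_w$, $u\in\F_w^b$ and $\beta\in\{0,1\}$, define the \emph{class}
\[
X_{j,u,\beta}=\{x\in X;\ x(j)=u,\ z_j(x)=\beta\}.
\]
There are $2wP$ classes. The conflict graph is the union of the complete bipartite graphs between $X_{j,u,0}$ and $X_{j,u,1}$.

\begin{theorem}\label{th:main}
There is a constant $k_0$ such that the following hold for all $k\ge k_0$ and $d\ge2$.
\begin{enumerate}
\item[(a)] For every labeling $z$ and every prime power $q$, there is a block length $n$ for which $\I_z$ satisfies
\[
\lambda^*(n,q)\le16^d\,(6\log k)^{d^2-1}.
\]
\item[(b)] For a random labeling $z$, with probability at least $1-1/k$, every linear index code for $\I_z$, over any field and of any block length, has length
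\[
\ell>\frac{k^{1/2-1/(2d)}}{39\log k}.
\]
\end{enumerate}
\end{theorem}

Already for $d=2$, the vector linear rate is $O(\log^3k)$ and the scalar linear rate is $\Omega(k^{1/4}/\log k)$.

\section{Construction of Vector Linear Codes}\label{sec:code}

In this section we prove Theorem~\ref{th:main}(a). Fix a finite field $\F$ of characteristic $p$.

\begin{definition}
A function $M:X\times X\to\F^{n\times n}$ has \emph{width} at most $r$ if there are functions $U_a,V_a:X\to\F^{n\times n}$ such that
\[
M(x,y)=\sum_{a=1}^rU_a(x)V_a(y)\quad\text{for all }x,y\in X.
\]
\end{definition}

The order of the two factors matters. We use three immediate properties.
\begin{enumerate}
\item[(W1)] The width of a sum is at most the sum of the widths. Multiplication by a constant matrix, on either side, does not increase the width.
\item[(W2)] The width of $M(x,y)\otimes M'(x,y)$ is at most the product of the widths. This includes multiplication by a scalar function, for which $n=1$.
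\item[(W3)] A scalar function of $(x,y)$ that depends on $x$ only through a quantity with $r$ possible values has width at most $r$.
\end{enumerate}

\begin{lemma}\label{lem:code}
Suppose that $M$ has width at most $r$, that $M(x,x)=I$ for all $x$, and that $M(x,y)=0$ whenever $y\in N(x)$. Then there is a linear index code of block length $n$ and rate $r$.
\end{lemma}
\begin{IEEEproof}
The sender transmits the $r$ vectors $\sum_yV_a(y)\xi_y\in\F^n$. Client $x$ multiplies the $a$th vector by $U_a(x)$ and adds the results, obtaining $\sum_yM(x,y)\xi_y$. This is $\xi_x$ plus a combination of messages that the client knows.
\end{IEEEproof}

If a function takes different values at $x$ and $y$, then $x$ and $y$ differ in some coordinate. The next lemma splits the identity matrix among these coordinates. The width of the pieces is bounded, however complicated the function is.

\begin{lemma}\label{lem:split}
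For every function $h:X\to\{0,1\}$ there are an integer $t$ and functions $Q_1,\dots,Q_b:X\times X\to\F^{t\times t}$, each of width at most $16$, such that
\begin{enumerate}
\item[(Q1)] $Q_c(x,y)=0$ if $h(x)=h(y)$ or $x_c=y_c$;
\item[(Q2)] $\sum_{c=1}^bQ_c(x,y)=I$ if $h(x)\ne h(y)$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Extend $h$ by zero to $\Omega^b$, and regard its values as elements of $\F_p$. Take a vector space over $\F$ with one basis vector $e_g$ for each function $g:\Omega^b\to\F_p$, and let $t$ be its dimension. Define linear maps $S$, $E$ and $T_x$, for $x\in\Omega^b$, by
\[
Se_g=e_{g+h},\qquad Ee_g=g(0)e_g,\qquad T_xe_g=e_{g(\cdot+x)}.
\]
The map $E_x=T_x^{-1}ET_x$ multiplies $e_g$ by $g(x)$, and $S^{-1}E_xS$ multiplies it by $g(x)+h(x)$. Hence
\begin{equation}\label{eq:comm}
S^{-1}E_xS-E_x=h(x)I .
\end{equation}

The translation $T_x$ is a product of $b$ translations, one for each coordinate of $x$. Therefore
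\[
E_x=A_1(x)A_2(x)\cdots A_{2b+1}(x),
\]
where the middle factor is $E$, every other factor depends on a single coordinate of $x$, and each coordinate has two factors. For $0\le i\le2b+1$, let
\[
W_i(x,y)=A_1(x)\cdots A_i(x)\,A_{i+1}(y)\cdots A_{2b+1}(y).
\]
Each $W_i$ has width at most one. The differences $W_i-W_{i-1}$ add up to $E_x-E_y$, and the $i$th difference vanishes when $A_i(x)=A_i(y)$. In particular, the middle difference is zero.

Let $R_c$ be the sum of the two differences that belong to coordinate $c$. Then $R_c$ has width at most $4$, it vanishes when $x_c=y_c$, and $\sum_cR_c(x,y)=E_x-E_y$. Define
\[
Q_c(x,y)=\big(h(x)-h(y)\big)\big(S^{-1}R_c(x,y)S-R_c(x,y)\big).
\]
Its width is at most $2\cdot8$, and (Q1) holds. By Eq.~\eqref{eq:comm},
\[
\sum_cQ_c(x,y)=\big(h(x)-h(y)\big)^2I,
\]
which gives (Q2).
\end{IEEEproof}

Apply Lemma~\ref{lem:split} to each of the functions $z_j$, and let $\F^n$ be the tensor product of the $w$ resulting spaces. Let $Q_{j,c}(x,y)$ act on the $j$th factor as the matrix $Q_c(x,y)$ obtained for $z_j$, and as the identity on the other factors. Matrices with different first indices then commute. By (W2), a product of $s$ of these functions with distinct first indices has width at most $16^s$.

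We first describe the code for $d=2$. Let
\[
M(x,y)=I-\sum_{j\in\F_w}\sum_{c=1}^b\mathbf{1}[x_c(j)=y_c(j)]\,Q_{j,c}(x,y).
\]
Suppose that $x(l)=y(l)$ and $z_l(x)\ne z_l(y)$. By (Q1), only coordinates with $x_c\ne y_c$ contribute. Two distinct polynomials of degree at most one that agree at $l$ agree nowhere else. Thus $M(x,y)=I-\sum_cQ_{l,c}(x,y)=0$.

For larger $d$, a coordinate with $x_c\ne y_c$ only confines $l$ to a list of at most $d-1$ points, and different coordinates give different lists. The following definition reconciles these lists.

\begin{definition}\label{def:chi}
For $J\subseteq\F_w$ and $\gamma:J\to[b]$, let $\chi_{J,\gamma}(x,y)=1$ if the elements of $J$ can be ordered as $j_1,\dots,j_s$ so that, for each $i\in[s]$, the polynomials $x_{\gamma(j_i)}$ and $y_{\gamma(j_i)}$ agree at all of $j_1,\dots,j_i$. Otherwise, let $\chi_{J,\gamma}(x,y)=0$. For $J=\emptyset$ the value is $1$.
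\end{definition}

\begin{IEEEproof}[Proof of Theorem~\ref{th:main}(a)]
Define, pointwise on $X\times X$,
\begin{equation}\label{eq:M}
M=\sum_{\substack{J\subseteq\F_w\\|J|<d}}(-1)^{|J|}\sum_{\gamma:J\to[b]}\chi_{J,\gamma}\prod_{j\in J}Q_{j,\gamma(j)}.
\end{equation}
We check the three hypotheses of Lemma~\ref{lem:code}.

\emph{1) Width.} If $|J|=s$, then $\chi_{J,\gamma}$ depends on $x$ only through the $s^2$ values $x_{\gamma(j)}(j')$ with $j,j'\in J$. By (W3), its width is at most $w^{s^2}$. Since $b\le w$, the width of $M$ is at most
\[
\sum_{s=0}^{d-1}w^s\,b^s\,w^{s^2}\,16^s\le16^d\,w^{d^2-1}.
\]

\emph{2) Diagonal.} By (Q1), only the term $J=\emptyset$ survives when $x=y$. Thus $M(x,x)=I$.

\emph{3) Conflicts.} Suppose that $x(l)=y(l)$ and $z_l(x)\ne z_l(y)$. Put
\[
D=\{j;\ z_j(x)\ne z_j(y)\},\qquad C=\{c;\ x_c\ne y_c\},
\]
so that $l\in D$. We omit the argument $(x,y)$ below.

By (Q1), a term of Eq.~\eqref{eq:M} vanishes unless $J\subseteq D$ and $\gamma(J)\subseteq C$. By (Q1) and (Q2), $\sum_{c\in C}Q_{j,c}=I$ for every $j\in D$. Multiply each remaining term by this identity for all $j\in D\setminus J$, and expand. Since the factors commute, we get
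\[
M=\sum_{\gamma:D\to C}\Bigg(\sum_{\substack{J\subseteq D\\|J|<d}}(-1)^{|J|}\chi_{J,\gamma|_J}\Bigg)\prod_{j\in D}Q_{j,\gamma(j)} .
\]

We show that the inner sum is zero for each $\gamma:D\to C$. Call $J\subseteq D$ \emph{good} if $\chi_{J,\gamma|_J}=1$. If a nonempty good set $J$ is ordered as in Definition~\ref{def:chi}, then the distinct polynomials $x_{\gamma(j_s)}$ and $y_{\gamma(j_s)}$ agree on all of $J$, so $|J|<d$. The inner sum is therefore the sum of $(-1)^{|J|}$ over all good sets.

Now let $J\subseteq D\setminus\{l\}$. If $J\cup\{l\}$ is good, then deleting $l$ from its ordering shows that $J$ is good. If $J$ is good, then placing $l$ first shows that $J\cup\{l\}$ is good, because $x_c(l)=y_c(l)$ for every $c$. The good sets thus come in pairs of opposite sign, and $M(x,y)=0$.

Lemma~\ref{lem:code} and the bound $w\le6\log k$ complete the proof.
\end{IEEEproof}

\section{Lower Bound on the Length}\label{sec:lower}

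In this section we prove Theorem~\ref{th:main}(b). We show that a linear code of length $\ell$ yields $2wP$ subspaces of $\F^\ell$ that confine the label of every vertex to a list of $\ell$ candidates. We then show that there are too few systems of lists to cover a random labeling.

\begin{definition}
An \emph{arrangement of dimension $\ell$} consists of a field $\F$ and subspaces $L_{j,u,\beta}\subseteq\F^\ell$, for $j\in\F_w$, $u\in\F_w^b$ and $\beta\in\{0,1\}$. A label $\zeta\in\{0,1\}^w$ is \emph{admissible} at $x\in X$ if
\begin{equation}\label{eq:adm}
\bigcap_{j\in\F_w}L_{j,x(j),\zeta_j}\ \not\subseteq\ \sum_{j\in\F_w}L_{j,x(j),1-\zeta_j}.
\end{equation}
The \emph{table} of the arrangement is the set of all pairs $(x,\zeta)$ such that $\zeta$ is admissible at $x$.
\end{definition}

These notions do not refer to any labeling.

\begin{lemma}\label{lem:list}
In an arrangement of dimension $\ell$, at most $\ell$ labels are admissible at each vertex.
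\end{lemma}
\begin{IEEEproof}
Fix $x$. For each admissible $\zeta$, choose a vector $v_\zeta$ in the left side of Eq.~\eqref{eq:adm} and outside the right side. Any other admissible label $\zeta'$ has $\zeta'_j=1-\zeta_j$ for some $j$, so $v_{\zeta'}$ lies in the right side for $\zeta$. Hence no $v_\zeta$ is in the span of the others, and these vectors are linearly independent.
\end{IEEEproof}

\begin{lemma}\label{lem:arr}
If the restriction of $\I_z$ to $Y\subseteq X$ has a linear index code of length $\ell$, then there is an arrangement of dimension $\ell$ in which $z(x)$ is admissible at $x$ for all $x\in Y$.
\end{lemma}
\begin{IEEEproof}
For $x\in Y$, let $v_x\in\F^\ell$ be the broadcast when the first packet of $\xi_x$ is $1$ and all other packets of all messages are $0$. Then
\begin{equation}\label{eq:dec}
v_x\notin\spn\{v_y;\ y\in N(x)\cap Y\}.
\end{equation}
Indeed, otherwise an input supported on $N(x)\cap Y$ would give client $x$ the same broadcast and the same side information, although it has $\xi_x=0$.

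Let $L_{j,u,\beta}=\spn\{v_y;\ y\in X_{j,u,\beta}\cap Y\}$. For $\zeta=z(x)$, the left side of Eq.~\eqref{eq:adm} contains $v_x$, and the right side is the span in Eq.~\eqref{eq:dec}.
\end{IEEEproof}

It remains to count the tables, over all fields at once.

\begin{lemma}\label{lem:patterns}
Let $B_1,\dots,B_m$ be matrices with at most $s$ rows, where $m,s\ge1$. Suppose that each entry is, up to sign, $0$, $1$, or one of $\nu$ variables. As the variables take values in arbitrary fields, the vector $(\rank B_1,\dots,\rank B_m)$ takes at most $(ms+1)^{2\nu+4}$ values.
\end{lemma}
\begin{IEEEproof}
Let $\rho^1,\dots,\rho^\kappa$ be the distinct rank vectors, in nonincreasing order of the sum of their entries. Let $\rho^i$ be attained at a point $a^i$ over some field. For each $e\in[m]$, choose a minor of $B_e$ of order $\rho^i_e$ that is nonzero at $a^i$, where the minor of order zero is $1$. Let $g_i$ be the product of these $m$ minors, viewed as a polynomial with integer coefficients.

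We have $g_i(a^i)\ne0$. If $i<i'$, then $\rho^i_e>\rho^{i'}_e$ for some $e$, so $g_i(a^{i'})=0$. It follows that the $2^\kappa$ subset sums of $g_1,\dots,g_\kappa$ are distinct. Indeed, a nontrivial relation with coefficients in $\{0,\pm1\}$ fails at $a^{i'}$, where $i'$ is the largest index that occurs in it.

Each $g_i$ has degree at most $ms$, so at most $\Delta=(ms+1)^\nu$ monomials occur in total. The coefficients of $g_i$ have absolute value at most $(s!)^m\le s^{sm}$. Therefore
\[
2^\kappa\le(3\kappa s^{sm})^\Delta .
\]
Since $\log(3\kappa)\le2\sqrt\kappa$, this gives
\[
\kappa\le\Delta(2\sqrt\kappa+ms^2)\le\Delta\sqrt\kappa\,(ms+1)^2,
\]
and the lemma follows.
\end{IEEEproof}

\begin{lemma}\label{lem:tables}
For large $k$ and $1\le\ell\le k$, the arrangements of dimension $\ell$ have at most $k^{40wP\ell^2}$ different tables.
\end{lemma}
\begin{IEEEproof}
Write each $L_{j,u,\beta}$ as the column space of an $\ell\times\ell$ matrix $G_{j,u,\beta}$. Treat the $\nu=2wP\ell^2$ entries of these matrices as variables.

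Fix $x$ and $\zeta$. The left side of Eq.~\eqref{eq:adm} is the projection onto $v$ of the solution space of
\[
v=G_{j,x(j),\zeta_j}\,\alpha_j\qquad(j\in\F_w),
\]
where $v$ and the $\alpha_j$ range over $\F^\ell$. Its intersection with the right side is obtained in the same way after adding the equation
\[
v=\sum_jG_{j,x(j),1-\zeta_j}\,\alpha'_j .
\]
The label is admissible exactly when the two projections have different dimensions.

For a system $Bv+B'\alpha=0$, the projection onto $v$ has dimension $\ell-\rank[B|B']+\rank B'$. Hence admissibility is determined by the ranks of four matrices of the form required in Lemma~\ref{lem:patterns}, each with at most $s=(w+1)\ell$ rows.

The whole table is thus determined by the ranks of $m=4k2^w\le4k^7$ matrices. For large $k$ we have $ms+1\le k^9$ and $wP\ge9$. By Lemma~\ref{lem:patterns}, the number of tables is at most $k^{36wP\ell^2+36}\le k^{40wP\ell^2}$.
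\end{IEEEproof}

\begin{proposition}\label{prop:her}
Let $k$ be large and let $z$ be a random labeling. With probability at least $1-1/k$, the following holds for all $Y\subseteq X$ and $\ell\ge1$. If the restriction of $\I_z$ to $Y$ has a linear index code of length $\ell$, over any field and of any block length, then
\[
|Y|<42\,wP\ell^2 .
\]
\end{proposition}
\begin{IEEEproof}
The conclusion is trivial for $\ell>k$. Fix $\ell\le k$ and put $\sigma=42wP\ell^2$. If the conclusion fails for $\ell$, then by Lemma~\ref{lem:arr} the table of some arrangement of dimension $\ell$ contains $(x,z(x))$ for $\sigma$ vertices $x$.

For a fixed table and a fixed set of $\sigma$ vertices, Lemma~\ref{lem:list} and Eq.~\eqref{eq:par} bound the probability of this event by $(\ell/2^w)^\sigma\le k^{-2\sigma}$. There are at most $k^\sigma$ such sets. By Lemma~\ref{lem:tables}, the probability of failure for this $\ell$ is at most
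\[
k^{40wP\ell^2-\sigma}\le k^{-2}.
\]
Summing over $\ell\le k$ completes the proof.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:main}(b)]
Take $Y=X$ in Proposition~\ref{prop:her}. By Eq.~\eqref{eq:par}, $k<42w^2k^{1/d}\ell^2$. The bound follows because $\sqrt{42}\,w<39\log k$.
\end{IEEEproof}

\section{Consequences for Index and Network Codes}\label{sec:consequences}

\subsection{Block Encoding}

\begin{corollary}\label{cor:gap}
For every $\varepsilon>0$ there is a constant $c$ such that, for all large $k$, some instance with $k$ messages and $k$ clients has the following two properties for every prime power $q$:
\begin{align*}
\lambda^*(n,q)&\le(\log k)^c&&\text{for some }n,\\
\lambda^*(n,q)&\ge k^{1/2-\varepsilon}/n&&\text{for all }n.
\end{align*}
Moreover, there are instances for which
\[
\frac{\min_q\lambda^*(1,q)}{\sup_q\inf_n\lambda^*(n,q)}\ge k^{1/2-o(1)}.
\]
\end{corollary}
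\begin{IEEEproof}
For the first claim, apply Theorem~\ref{th:main} with a fixed $d\ge\max(2,1/\varepsilon)$. For the second, take $d=\lceil(\log k)^{1/3}\rceil$. The bound in part (a) is then $k^{o(1)}$, and the bound in part (b) is $k^{1/2-o(1)}$.
\end{IEEEproof}

Thus, even with $k^{0.49}$ packets per message and a free choice of field, linear codes can miss the best linear rate by a polynomial factor.

\subsection{Mixed and Additive Codes}

A sender may divide the clients into groups $Y_1,Y_2,\dots$ and serve each group with a linear code over a different field, as in \cite{LS09}. This does not help here. If the codes have lengths $\ell_1,\ell_2,\dots$, then Proposition~\ref{prop:her} gives
\[
k<42\,wP\sum_i\ell_i^2\le42\,wP\Big(\sum_i\ell_i\Big)^2,
\]
so the total length obeys the bound of Theorem~\ref{th:main}(b). A polynomial bound also holds for a wider class of non-linear codes.

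\begin{definition}[Additive Code]
Let the messages belong to an alphabet $\Sigma\supseteq\{0,1\}$. An index code is \emph{additive} if its broadcast has the form $\sum_x\phi_x(\xi_x)$, where the $\phi_x$ are arbitrary maps from $\Sigma$ to a finite abelian group $\Gamma$. The decoders are arbitrary. We say that the code uses $\lceil\log|\Gamma|\rceil$ bits.
\end{definition}

\begin{theorem}\label{th:additive}
Let $k$ be large and let $z$ be a random labeling. With probability at least $1-1/k$, every additive code for $\I_z$ uses at least
\[
\left(\frac{k^{1-1/d}}{180\log^2k}\right)^{1/3}
\]
bits.
\end{theorem}
\begin{IEEEproof}
Consider an additive code that uses $r\le k$ bits, and put $g_x=\phi_x(1)-\phi_x(0)$. For $Y\subseteq X$, let $\langle Y\rangle$ be the set of all sums $\sum_{y\in Y}\epsilon_yg_y$ with $\epsilon_y\in\{0,\pm1\}$. We have $g_x\notin\langle N(x)\rangle$, since otherwise client $x$ would confuse two binary inputs that differ at $x$.

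Call $Y$ \emph{dissociated} if the $2^{|Y|}$ subset sums of $(g_y)_{y\in Y}$ are distinct. Such a set has at most $r$ elements. Go through the classes in turn. In each class $X_{j,u,\beta}$, choose successively $r$ sets, each a maximal dissociated set among the vertices of the class that belong to no earlier chosen set. If $Y$ is the $i$th of these sets, write $L^i_{j,u,\beta}=\langle Y\rangle$.

At most $2wPr^2$ vertices are chosen in all. By maximality, a vertex $x\in X_{j,u,\beta}$ that is never chosen has $g_x\in L^i_{j,u,\beta}$ for every $i\in[r]$.

Now call $\zeta$ admissible at $x$ if
\begin{equation}\label{eq:adm2}
\bigcap_{j,i}L^i_{j,x(j),\zeta_j}\ \not\subseteq\ \sum_{j,i}L^i_{j,x(j),1-\zeta_j},
\end{equation}
where the right side is a sumset. The chosen sets are disjoint, so for $\zeta=z(x)$ the right side is contained in $\langle N(x)\rangle$. Hence $z(x)$ is admissible at every vertex $x$ that is never chosen.

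At most $r$ labels are admissible at any vertex. Suppose that there are $r+1$, and choose an element witnessing Eq.~\eqref{eq:adm2} for each. Since $2^{r+1}>|\Gamma|$, two subset sums of the witnesses coincide. So the witness for some label $\zeta$ is a combination of the other $r$ witnesses with coefficients in $\{0,\pm1\}$. The $i$th of these lies in $L^i_{j,x(j),1-\zeta_j}$ for any $j$ at which its label differs from $\zeta$. All these sets are symmetric and contain $0$. The witness for $\zeta$ therefore lies in the right side of Eq.~\eqref{eq:adm2}, a contradiction.

The admissible pairs are determined by $\Gamma$ and by $2wPr$ lists of $r$ elements of $\Gamma$, padded with zeros. Since $\Gamma$ is a product of $r$ cyclic groups of order at most $2^r$, there are at most $2^{r^2}2^{2wPr^3}\le2^\sigma$ choices, where $\sigma=3wPr^3$.

As in Proposition~\ref{prop:her}, the probability that some choice makes $z(x)$ admissible at $\sigma$ vertices is at most $2^\sigma k^{-\sigma}\le k^{-2}$. With probability at least $1-1/k$, this happens for no $r\le k$. In that case
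\[
k\le3wPr^3+2wPr^2\le5w^2k^{1/d}r^3,
\]
and the theorem follows from $w\le6\log k$.
\end{IEEEproof}

\subsection{Network Coding}

The M-network \cite{MEHK03} has a vector linear solution and no scalar linear one. Our instances give networks in which a polynomial increase of all capacities still does not allow a scalar linear solution.

\begin{corollary}
For every $\varepsilon\in(0,1/2)$ and all large $k$, there is an acyclic network with $2k+2$ nodes, $k$ source--terminal pairs and edges of unit capacity that has a vector linear solution over every finite field. It has no scalar linear solution over any field, even if every edge is replaced by $\lfloor k^{1/2-\varepsilon}\rfloor$ parallel copies.
\end{corollary}
\begin{IEEEproof}
Fix $d\ge1/\varepsilon$ and a labeling that satisfies Theorem~\ref{th:main}(b), and let $r=16^dw^{d^2-1}$. Take a source and a terminal for each $x\in X$, and two further nodes $v$ and $v'$. Join every source to $v$, and to the terminals of the clients that know its message. Add $r$ parallel edges from $v$ to $v'$, and $r$ parallel edges from $v'$ to every terminal.

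The code of Section~\ref{sec:code} solves this network. A scalar linear solution of the enlarged network would carry a scalar linear index code from $v$ to $v'$, of length at most $rk^{1/2-\varepsilon}$. For large $k$, this contradicts Theorem~\ref{th:main}(b).
\end{IEEEproof}

\section{Discussion}\label{sec:discussion}

\subsection{The Haemers Bound}

The Haemers bound of a graph over $\F$ is the least rank of a matrix with ones on the diagonal and zeros at all pairs of distinct non-adjacent vertices \cite{H78}. It equals the least length of a scalar linear index code for that side information graph \cite{BBJK11}. The fractional Haemers bound replaces the entries by $n\times n$ blocks, divides the rank by $n$, and takes the infimum over $n$ \cite{B13,BC19}.

A function of width $r$ is a block matrix of rank at most $rn$. Theorem~\ref{th:main} therefore gives graphs on $k$ vertices whose Haemers bound is at least $k^{1/2-\varepsilon}$ over every field, and whose fractional Haemers bound is polylogarithmic over every finite field.

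\subsection{Limits of the Results}

We have not determined the largest possible ratio between the scalar and vector linear rates. It lies between $k^{1/2-o(1)}$ and $k$. Our argument stops at the exponent $1/2$ because a subspace of $\F^\ell$ has about $\ell^2$ parameters, while a labeling has only $O(k\log k)$ bits.

The vector code is explicit for every labeling, but the hard labelings are found by a random choice. For fixed $d$ and $q$, the block length of our code is $2^{k(\log k)^{O(1)}}$, whereas we prove only that a polynomial block length is necessary. Theorem~\ref{th:additive} does not cover arbitrary non-linear encoders.

Finally, the minrank of a random graph of constant density over a fixed finite field is of order $k/\log k$ \cite{GRW18}, and the proof is a counting argument. Our instances form a random family on which counting gives a polynomial bound for scalar codes that is false for vector codes. Whether vector codes gain substantially on the uniform random graph is not settled here.

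\section{Conclusion}\label{sec:conclusion}

We constructed index coding instances on which dividing the messages into packets lowers the linear rate from at least $k^{1/2-\varepsilon}$ to a power of $\log k$. The upper bound holds over every finite field, and the lower bound over every field. Hence the advantage of vector linear codes identified in \cite{ESG10} can be exponential, and the minrank does not approximate the best linear rate within a factor of $k^{1/2-\varepsilon}$, even for symmetric side information.

\begin{thebibliography}{99}

\bibitem{BK06} Y.~Birk and T.~Kol, ``Coding on demand by an informed source (ISCOD) for efficient broadcast of different supplemental data to caching clients,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, 2006.

\bibitem{BBJK11} Z.~Bar-Yossef, Y.~Birk, T.~S. Jayram, and T.~Kol, ``Index coding with side information,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, 2011.

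\bibitem{ESG10} S.~El~Rouayheb, A.~Sprintson, and C.~Georghiades, ``On the index coding problem and its relation to network coding and matroid theory,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, 2010. arXiv:0810.0068.

\bibitem{EEL15} M.~Effros, S.~El~Rouayheb, and M.~Langberg, ``An equivalence between network coding and index coding,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, 2015. arXiv:1211.6660.

\bibitem{MEHK03} M.~M\'edard, M.~Effros, T.~Ho, and D.~Karger, ``On coding for non-multicast networks,'' in \emph{Proc. Allerton Conf.}, 2003.

\bibitem{AHLSW08} N.~Alon, A.~Hassidim, E.~Lubetzky, U.~Stav, and A.~Weinstein, ``Broadcasting with side information,'' in \emph{Proc. FOCS}, 2008.

\bibitem{H19} I.~Haviv, ``Topological bounds on the dimension of orthogonal representations of graphs,'' \emph{European J. Combin.}, vol.~81, 2019.

\bibitem{AM21} M.~Alishahi and F.~Meunier, ``Topological bounds for graph representations over any field,'' \emph{SIAM J. Discrete Math.}, vol.~35, 2021.

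\bibitem{H78} W.~Haemers, ``An upper bound for the Shannon capacity of a graph,'' \emph{Colloq. Math. Soc. J\'anos Bolyai}, vol.~25, 1978.

\bibitem{B13} A.~Blasiak, ``A graph-theoretic approach to network coding,'' Ph.D. dissertation, Cornell University, 2013.

\bibitem{BC19} B.~Bukh and C.~Cox, ``On a fractional version of Haemers' bound,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, 2019.

\bibitem{LS09} E.~Lubetzky and U.~Stav, ``Nonlinear index coding outperforming the linear optimum,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, 2009.

\bibitem{BKL11} A.~Blasiak, R.~Kleinberg, and E.~Lubetzky, ``Lexicographic products and the power of non-linear network coding,'' in \emph{Proc. FOCS}, 2011.

\bibitem{P17} A.~Potechin, ``A note on amortized branching program complexity,'' in \emph{Proc. CCC}, 2017.

\bibitem{R92} A.~A. Razborov, ``On submodular complexity measures,'' in \emph{Boolean Function Complexity}. Cambridge University Press, 1992.

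\bibitem{AARV17} B.~Applebaum, B.~Arkis, P.~Raykov, and P.~N. Vasudevan, ``Conditional disclosure of secrets: Amplification, closure, amortization, lower-bounds, and separations,'' in \emph{Proc. CRYPTO}, 2017.

\bibitem{AA18} B.~Applebaum and B.~Arkis, ``On the power of amortization in secret sharing: $d$-uniform secret sharing and CDS with constant information rate,'' in \emph{Proc. TCC}, 2018.

\bibitem{KW90} M.~Karchmer and A.~Wigderson, ``Monotone circuits for connectivity require super-logarithmic depth,'' \emph{SIAM J. Discrete Math.}, vol.~3, 1990.

\bibitem{PR92} P.~Pudl\'ak and V.~R\"odl, ``A combinatorial approach to complexity,'' \emph{Combinatorica}, vol.~12, 1992.

\bibitem{RBG01} L.~R\'onyai, L.~Babai, and M.~K. Ganapathy, ``On the number of zero-patterns of a sequence of polynomials,'' \emph{J. Amer. Math. Soc.}, vol.~14, 2001.

\bibitem{N18} P.~Nelson, ``Almost all matroids are nonrepresentable,'' \emph{Bull. London Math. Soc.}, vol.~50, 2018.

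\bibitem{GRW18} A.~Golovnev, O.~Regev, and O.~Weinstein, ``The minrank of random graphs,'' \emph{IEEE Trans. Inf. Theory}, vol.~64, 2018.

\end{thebibliography}
\end{document}
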